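# Quadratic triangulations of all large dilations of a lattice polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large dilation of a lattice polytope has a triangulation that is regular, unimodular and flag. In fixed dimension, the threshold is polynomial in the volume. The main tool is edge subdivision, carried out one dimension higher and followed by taking a hyperplane section.

## 1. Introduction

Let $P\subset\mathbb R^d$ be a $d$-dimensional lattice polytope. A lattice triangulation of $P$ is

- *unimodular* if all its $d$-simplices have normalized volume $1$;
- *regular* if its $d$-simplices are the domains of linearity of a convex function;
- *flag* if every set of pairwise adjacent vertices is a face.

A triangulation with all three properties is *quadratic*.

### Previous results

Knudsen, Mumford and Waterman [KKMS] proved the following in 1973; see also [HPPS, §4].

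> **KMW Theorem.** For every lattice polytope $P$ there is a positive integer $c$ such that $cP$ has a regular unimodular triangulation.

Haase, Paffenholz, Piechnik and Santos [HPPS] made this effective, with a factor $c$ that is doubly exponential in the volume of $P$. They also showed that if $P$ already has a quadratic triangulation, then so do its dilations. Liu [Liu] proved that $cP$ has a unimodular triangulation for *all* sufficiently large $c$. His theorem asserts neither regularity nor flagness. In dimension three, unimodular triangulations exist for all $c\ge6$ [SZ].

These results leave the following problem. *Does every lattice polytope have a dilation with a quadratic triangulation? Do all large dilations have one?* To my knowledge, even the first question was open. See [BGT] and [HPPS] for background.

### New results

We answer both questions positively.

**Theorem A.** *For every $d\geq 1$ there is a constant $C_d$ with the following property. Let $T$ be a regular lattice triangulation of a $d$-dimensional lattice polytope $P$, whose simplices have normalized volume at most $V$. Then for every integer*
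$$c\ \ge\ (2V)^{C_d}$$
*the polytope $cP$ has a quadratic triangulation that refines $cT$.*

Every lattice polytope has a regular lattice triangulation, so one can always take $V=\operatorname{Vol}(P)$. Thus Theorem A adds flagness to the KMW theorem, and adds both regularity and flagness to Liu's theorem. In fixed dimension, it also replaces the doubly exponential bound of [HPPS] by a polynomial one.

When a regular unimodular triangulation is given, we also get an explicit factor.

**Theorem B.** *If $P$ has a regular unimodular triangulation, then $q^dP$ has a quadratic triangulation for every integer $q\ge2$.*

The Stanley–Reisner ideal of a regular unimodular triangulation is an initial ideal of the toric ideal [Stu, Ch. 8]. This gives:

**Corollary.** *For all $c\ge(2\operatorname{Vol}P)^{C_d}$, the toric ideal of $cP$ has an initial ideal generated by squarefree quadratic monomials.*

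Quadratic initial ideals that need not be squarefree were known for large $c$ [ERT, BGT].

Our constant $C_d$ is very large. We do not decide whether the threshold in Theorem A can be made independent of $V$.

### Method and credit

The starting point is an idea of Lutz and Nevo [LN]: edge subdivisions preserve flagness, and suitably ordered edge subdivisions do the work of a barycentric subdivision.

In a fan, subdividing an edge $\{u,w\}$ at $u+w$ also preserves lattice indices. However, the new vertex leaves the hyperplane containing the polytope. We therefore subdivide a pyramid over the fan, and then use further edge subdivisions to cut out a dilated copy of the polytope. One version of this construction produces flagness (§4). Another reduces all volumes greater than $1$ by a constant factor at once (§5).

Three other ideas are borrowed. Reducing volumes with lattice points of fundamental parallelepipeds goes back to [KKMS]. Adapting a fan to a hyperplane by edge subdivisions is due to De Concini and Procesi [DP]. Combining two coprime dilation factors is Liu's strategy [Liu].

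Apart from standard facts on regular subdivisions [DRS], the only result used in the proofs of Theorems A and B is the KMW theorem. We apply it to a single simplex that depends only on $d$.

## 2. Triangulations of cones

Let $N$ be a lattice and $C\subset N_{\mathbb R}$ a full-dimensional pointed rational polyhedral cone. A *triangulation* of $C$ is a simplicial fan $\Sigma$ with support $C$, together with a nonzero lattice vector on each ray. These vectors are the *vertices*. We identify each cone with its vertex set, so $\Sigma$ is also an abstract simplicial complex. The words "lies in" refer to geometric containment.

The *multiplicity* of a cone $\sigma$ is
$$\operatorname{mult}(\sigma)=[N\cap\operatorname{span}\sigma:\mathbb Z\sigma].$$
The triangulation is *unimodular* if all multiplicities are $1$. Regular, flag and quadratic triangulations are defined as for polytopes. We use the following standard fact.

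**(R)** Suppose $\Sigma$ is regular and $\Sigma'$ refines it. Suppose a continuous function $g$ is convex on each maximal cone of $\Sigma$, and its domains of linearity there are the maximal cones of $\Sigma'$. Then $\Sigma'$ is regular.

Indeed, if $f$ certifies the regularity of $\Sigma$, take $f+\varepsilon g$ for small $\varepsilon>0$.

### Starring and edge subdivision

Let $G$ be a cone with at least two vertices, and let $m=\sum_{v\in G}\mu_vv\in N$ with all $\mu_v>0$. *Starring at $m$* replaces each cone $\sigma\supseteq G$ by the cones $(\sigma\setminus v)\cup\{m\}$, for $v\in G$, and their faces. We call $G$ the *center*. Then
$$\operatorname{mult}\big((\sigma\setminus v)\cup\{m\}\big)=\mu_v\operatorname{mult}(\sigma).\tag{1}$$
Starring never creates an edge between old vertices. It preserves regularity: apply (R) to the piecewise linear function that is $-1$ at $m$ and $0$ at all other vertices.

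*Subdividing the edge $\{u,w\}$* means starring at $u+w$. This has three further properties.

**(E1)** Each cone $(\sigma\setminus v)\cup\{u+w\}$ that replaces $\sigma$ generates the same group as $\sigma$.

**(E2)** The edge $\{u,w\}$ disappears. Every neighbor of $u+w$ other than $u,w$ was a common neighbor of $u$ and $w$.

**(E3)** Flagness is preserved [LN, Lemma 5.2].

To check (E3), note first that a clique avoiding $u+w$ is an old face not containing $\{u,w\}$. If a clique contains $u+w$, replacing that vertex by $u$ and $w$ gives an old clique, hence an old face. In both cases the clique is a face of the subdivision.

**Lemma 2.1 (cutting).** *Let $\Phi$ be a regular triangulation of a cone $K$, and let $\ell$ be a rational linear form taking both signs on $K$. Suppose that every vertex $w$ with $\ell(w)>0$ has $\ell(w)=1$, and that $\ell$ is an integer on all neighbors of such a vertex.*

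*Then, after finitely many subdivisions of edges on which $\ell$ changes sign, the vertices in $\ker\ell$ induce a regular triangulation of $K\cap\ker\ell$. We call it the slice. Moreover:*

1. *For every maximal cone $\tau$ of the slice, there are a maximal cone $\sigma$ of $\Phi$ and a vertex $w\in\sigma$ with $\ell(w)=1$ and $\mathbb Z\tau\oplus\mathbb Zw=\mathbb Z\sigma$.*
2. *Every new vertex is $u+w_1+\dots+w_k$, where $u,w_1,\dots,w_k$ are vertices of $\Phi$, all $\ell(w_i)=1$, and $1\le k\le-\ell(u)$.*

*Proof.* While there is an edge $\{u,w\}$ with $\ell(u)<0<\ell(w)$, subdivide one with $\ell(u)$ least. The new vertex has the integer value $\ell(u)+1\le0$, and every new edge contains it. So the hypotheses persist, and the number of sign-changing edges with that least value drops. The process therefore ends, and assertion 2 holds.

At the end, every cone meets $\ker\ell$ in a face. This gives the slice, which is regular by restriction of the convex function.

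A maximal cone $\tau$ of the slice meets the interior of $K$. It is therefore a facet of a maximal cone $\tau\cup\{w\}$ with $\ell(w)>0$. No positive vertices were created, so $w$ is a vertex of $\Phi$. Assertion 1 now follows from (E1). ∎

### Levels and steps

Fix an integer $n\ge2$ and assume $\operatorname{rank}N\le n$. Let $h\colon N\to\mathbb Z$ be a surjective homomorphism with $h\ge0$ on $C$. We call $h$ the *height*. Write $\Sigma_0$ for the subcomplex of $\Sigma$ on the vertices of height $0$; it may have no vertices.

A triangulation has *level $q$* if every vertex has height $0$ or $q$. Its multiplicities are then measured in the lattice
$$N_q=h^{-1}(q\mathbb Z)$$
and written $\operatorname{mult}_q$. Unimodularity also refers to $N_q$.

For example, let $C$ be the cone over $P\times\{1\}$ and let $h$ be the last coordinate. Triangulations of level $q$ are then exactly the lattice triangulations of $qP$, and $\operatorname{mult}_q$ is normalized volume.

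To control the size of vertices, fix a linear form $t\ge0$ on $C$. Let $\|\Sigma\|$ be the maximum of $t$ on the vertices of $\Sigma$.

**Definition.** A *$q$-step* replaces a regular triangulation $\Sigma$ of level $1$ by a regular refinement $\Sigma'$ of level $q$ such that
$$\Sigma'_0=\Sigma_0\qquad\text{and}\qquad\|\Sigma'\|\le3qn^2\|\Sigma\|.$$

A triangulation of level $q$ for $(N,h)$ has level $1$ for $(N_q,h/q)$. So steps can be iterated, and $k$ successive $q$-steps lead to level $q^k$.

## 3. The staircase construction

Let $\Sigma$ be a regular triangulation of $C$ of level $1$. Put
$$\widehat N=N\oplus\mathbb Zo,\qquad\widehat C=C+\mathbb R_{\ge0}\,o.$$
Let $\delta$ be the coefficient of $o$, and extend $h$ and $t$ by $h(o)=t(o)=0$.

For each positive integer $q$, projection along $o$ identifies $\widehat C\cap\{h=q\delta\}$ with $C$. It also identifies $\widehat N\cap\{h=q\delta\}$ with $N_q$. We use these identifications throughout.

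The join $\Sigma*o$ is a regular triangulation of $\widehat C$, with $\operatorname{mult}(\sigma\cup\{o\})=\operatorname{mult}(\sigma)$. We subdivide it using the following data:

- An ordering $v_1,v_2,\dots$ of the vertices of $\Sigma$, with those of height $1$ first.
- A family $\mathcal G$ of cones of $\Sigma$, none contained in another. Each has at least two vertices, and at least one vertex of height $1$.
- For each $G\in\mathcal G$, a lattice point $m_G=\sum_{v\in G}\mu_vv$ with $0<\mu_v\le1$. The coefficients depend on $G$.

For each $i$ with $h(v_i)=1$, in increasing order, perform **stage $i$**:

1. Subdivide $\{o,v_i\}$, creating $\hat v_i=o+v_i$.
2. For each $G\in\mathcal G$ whose first vertex is $v_i$, star at
$$o+m_G=(1-\mu_{v_i})\,o+\mu_{v_i}\hat v_i+\sum_{v\in G\setminus v_i}\mu_vv.\tag{2}$$

These moves are well defined. Every center before stage $i$ contains $v_j$ or $\hat v_j$ for some $j<i$. So $\{o,v_i\}$ and $G\cup\{o\}$ survive until stage $i$. After the first move of that stage, $\{o,\hat v_i\}\cup(G\setminus v_i)$ is a cone. Starring for another $G'$ in the same stage does not destroy it, because $G'\not\subseteq G$.

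We call the resulting regular triangulation $\Phi$ the *staircase*. A vertex is *lower* if $\delta=0$ and *upper* if $\delta=1$. All new vertices are upper, and the lower vertices still induce $\Sigma$. By (E2):

**(S)** In $\Phi$, the vertex $o$ is adjacent to no lower vertex of height $1$, and $\hat v_i$ is adjacent to no $v_j$ with $j<i$.

## 4. Obtaining flagness

In a barycentric subdivision, adjacent vertices have nested carriers. We produce this property without losing unimodularity.

**Proposition 4.1.** *Let $\Sigma$ be a regular unimodular triangulation of level $1$ with $\Sigma_0$ flag, and let $q\ge2$. Then $n-1$ suitable $q$-steps turn $\Sigma$ into a quadratic triangulation.*

*Proof.* For $x\in C$, let $S(x)$ be the vertex set of the smallest cone of $\Sigma$ containing $x$. For $x\in\widehat C$, define $S(x)$ by projecting to $C$. If points lie in a common cone of $\Sigma*o$, then $S$ of a positive combination of them is the union of their sets $S$. Throughout the proof, $S$ refers to the original $\Sigma$.

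We construct unimodular triangulations $\Sigma^1=\Sigma,\Sigma^2,\dots,\Sigma^n$ by $q$-steps, with the following properties.

**(F)** For each cone $\sigma$ of $\Sigma$, the cones of $\Sigma^k$ lying in $\sigma$ form a flag complex.

**(N$_k$)** If $\{x,y\}$ is an edge of $\Sigma^k$ with $h(x)>0$ and $|S(x)\cup S(y)|\le k$, then $S(x)$ and $S(y)$ are comparable under inclusion.

Both hold for $k=1$.

*Construction of $\Sigma^k$.* Regard $\Sigma^{k-1}$ as having level $1$. Order its vertices by nonincreasing $|S(v)|$, with those of height $0$ last. This is possible because the latter are vertices of $\Sigma$, and so have $|S(v)|=1$.

Let $\mathcal G$ consist of the edges $\{v,w\}$ that have an endpoint of height $1$ and for which $S(v),S(w)$ are incomparable with union of size $k$. Put $m_{\{v,w\}}=v+w$, and form the staircase $\Phi$ over $\Sigma^{k-1}$.

For $\{v_i,v_j\}\in\mathcal G$ with $i<j$, the move (2) is the subdivision of the edge $\{\hat v_i,v_j\}$. So $\Phi$ arises by edge subdivisions only, and is unimodular. By (E2),
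$$\{v_i,v_j\}\in\mathcal G,\ i<j\quad\Longrightarrow\quad\hat v_i\text{ is adjacent in }\Phi\text{ to neither }v_j\text{ nor }\hat v_j.\tag{3}$$

Upper vertices have height at most $2\le q$. So Lemma 2.1 applies to $\ell=h-q\delta$. Let $\Sigma^k$ be the slice. By that lemma it is regular, unimodular and of level $q$, and
$$\|\Sigma^k\|\le(2+q)\|\Sigma^{k-1}\|.$$
It refines $\Sigma^{k-1}$ and has the same part of height $0$. Thus we have made a $q$-step.

*Proof of (F).* Over a fixed cone $\sigma$ of $\Sigma$, we took the join of a flag complex with $o$, subdivided edges, and passed to an induced subcomplex. Each operation preserves flagness.

*Proof of (N$_k$).* Suppose an edge $\{x,y\}$ violates it. Put $R=S(x)\cup S(y)$. Then $|R|\le k$, and both $S(x)$ and $S(y)$ are proper subsets of $R$.

As points of the slice, $x$ and $y$ lie in one cone of $\Phi$. Let $D$ be the set of vertices of that cone that occur with positive coefficient in $x$ or in $y$. Then
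$$R=\bigcup_{z\in D}S(z),\qquad S(z)\subsetneq R\ \text{ for all }z\in D.\tag{4}$$
In particular, $D$ contains no vertex $o+m_G$, since $|S(o+m_G)|=k$.

The set $D$ contains some $\hat v_i$. Otherwise $\delta(x)=1$ forces $o\in D$, and then (S) gives $h(x)=0$. Choose the least such $i$.

By (S), every element of $D$ other than $o,v_i,\hat v_i$ is $v_j$ or $\hat v_j$ with $j>i$. For such a $j$, the pair $\{v_i,v_j\}$ is an edge of $\Sigma^{k-1}$, because $\Phi$ refines $\Sigma^{k-1}*o$. By (3), this edge is not in $\mathcal G$. Also $|S(v_i)\cup S(v_j)|\le k$.

So (N$_{k-1}$) and the definition of $\mathcal G$ show that $S(v_i)$ and $S(v_j)$ are comparable. Our ordering gives $S(v_j)\subseteq S(v_i)$. Hence $R=S(\hat v_i)$, contradicting (4).

*$\Sigma^n$ is flag.* Let $Q$ be a clique. If all its vertices have height $0$, it is a face because $\Sigma_0$ is flag. Otherwise choose $x\in Q$ of positive height with $|S(x)|$ as large as possible.

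Cones of $\Sigma$ have at most $n$ vertices, and vertices of height $0$ have $|S|=1$. So (N$_n$) gives $S(y)\subseteq S(x)$ for all $y\in Q$. Thus $Q$ and all its edges lie in one cone of $\Sigma$. By (F), $Q$ is a face. ∎

**Proof of Theorem B.** Apply Proposition 4.1 to the cone over $P\times\{1\}$, with $n=d+1$ and $t=0$. ∎

## 5. Reducing multiplicities

Put $\theta=(n+1)/(n+2)$. In this section $\Sigma$ is regular of level $1$, and $\Sigma_0$ is unimodular. Fix an ordering of the vertices with those of height $1$ first.

Let $\mathcal G$ be the family of inclusion-minimal cones of multiplicity greater than $1$. Each $G\in\mathcal G$ has a vertex of height $1$. It has at least two vertices, because a vector of height $1$ is primitive.

**Lemma 5.1.** *For each $G\in\mathcal G$ there is a lattice point $m_G=\sum_{v\in G}\mu_vv$ such that $0<\mu_v\le\theta$ for all $v\in G$, and $1-\mu_v\le\theta$ for the first vertex $v$ of $G$.*

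*Proof.* Represent the elements of $(N\cap\operatorname{span}G)/\mathbb ZG$ by points with coefficients in $[0,1)$. By minimality of $G$, a nonzero element has no zero coefficient.

Choose a subgroup of prime order $p$. On its nonzero elements, each coefficient takes each of the values $1/p,\dots,(p-1)/p$ exactly once. Each required upper bound therefore fails for at most $(p-1)/(n+2)$ of these elements. There are at most $n+1$ such bounds, so some nonzero element satisfies them all. ∎

Fix these points. Their heights satisfy $1\le h(m_G)<n$. We first reduce multiplicities at one particular, highly divisible level.

**Lemma 5.2.** *There is an integer $M\ge n^2$, depending only on $n$, with the following property. Every $\Sigma$ as above has a regular refinement $\Theta$ of level $M$ such that:*

1. *$\Theta_0=\Sigma_0$ and $\|\Theta\|\le Mn^2\|\Sigma\|$.*
2. *If $F'\in\Theta$ lies in $F\in\Sigma$ and has the same dimension, then $\operatorname{mult}_M(F')\le\operatorname{mult}(F)$. If also $\operatorname{mult}(F)>1$, then $\operatorname{mult}_M(F')\le\theta\operatorname{mult}(F)$.*

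*Proof.* Let $E=\{1,\dots,n\}\times\{1,\dots,n^2\}$, and define
$$\eta(y)=\sum_{(i,j)\in E}j\,y_{ij},\qquad W=\{y\in\mathbb R^E_{\ge0}:\eta(y)=1\}.$$
The simplex $(n^2)!\,W$ has integral vertices. By the KMW theorem there is a multiple $M$ of $(n^2)!$ such that $MW$ has a regular unimodular triangulation $U$. Fix $M$ and $U$.

For nonempty $E'\subseteq E$, let $Y$ be a maximal simplex of the restriction of $U$ to the face $MW\cap\mathbb R^{E'}$. By unimodularity,
$$\text{the vertices of }Y\text{ form a basis of }\{y\in\mathbb Z^{E'}:M\mid\eta(y)\}.\tag{5}$$

We refine $\Sigma$ three times.

First, star at all the points $m_G$, in any order. Each $G$ survives until its turn, because no member of $\mathcal G$ contains another. Every cone $F$ with $\operatorname{mult}(F)>1$ contains a member of $\mathcal G$. By (1), all its pieces of the same dimension then have multiplicity at most $\theta\operatorname{mult}(F)$. Cones of multiplicity $1$ are unchanged.

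Second, subdivide barycentrically the subcomplex on the vertices of positive height. That is, star at the sum of the vertices of each of its cones of size at least $2$, in order of decreasing size. By (1), this preserves multiplicities.

Label each vertex of positive height by a pair $(i,j)\in E$. Here $j$ is its height, and $i$ is the size of the cone it came from in this barycentric subdivision, with $i=1$ for vertices already present. Two such vertices in a common cone have different values of $i$.

Third, consider a current cone $\sigma$. Let $Z$ be its set of vertices of height $0$. Write its other vertices as $w_e$, $e\in E'$, indexed by their labels. If $E'\ne\emptyset$, subdivide $\sigma$ into the cones
$$Z\cup\Big\{\sum_{e\in E'}y_ew_e:\ y\text{ a vertex of }Y\Big\},$$
with $Y$ as in (5). These subdivisions agree on common faces. They define a triangulation $\Theta$ of level $M$ with $\Theta_0=\Sigma_0$.

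For regularity, extend the convex function of $U$ homogeneously to $\mathbb R^E_{\ge0}$. Pull it back along the piecewise linear map that sends $w_e$ to the $e$-th unit vector and vertices of height $0$ to zero. Then apply (R).

By (5), each displayed cone generates the group $\mathbb Z\sigma\cap N_M$. With $L=N\cap\operatorname{span}\sigma$, its multiplicity is therefore
$$[L\cap N_M:\mathbb Z\sigma\cap N_M]\le[L:\mathbb Z\sigma]=\operatorname{mult}(\sigma).$$
This proves assertion 2. The three refinements multiply $\|\cdot\|$ by at most $n$, $n$ and $M$ respectively, which completes assertion 1. ∎

The staircase transfers this reduction to levels coprime to $M$.

**Proposition 5.3.** *Let $q>1$ and $q\equiv1\pmod M$. If all multiplicities of $\Sigma$ are at most $V$, then there is a $q$-step after which all multiplicities are at most $\max(1,\theta V)$.*

*Proof.* Form the staircase $\Phi$ for $\mathcal G$ and the points of Lemma 5.1. Its upper vertices have height less than $n$, and only $o$ has height $0$.

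*Part 1: adjusting heights.* Consider the edges $\{u,v\}$ such that $u$ is upper with $2\le h(u)\le M$, and $v$ is lower with $h(v)=1$. While such an edge exists, subdivide one with $h(u)$ least. The process ends for the same reason as in Lemma 2.1. Call the result $\Phi'$.

The lower vertices of $\Phi'$ still induce $\Sigma$. Its upper vertices satisfy $h\le M+1$ and $t\le(n+M)\|\Sigma\|$. Using (S) for the vertex $o$, we also have:

**(H)** An upper vertex of $\Phi'$ adjacent to a lower vertex of height $1$ has height $1$ or $M+1$.

Write a maximal cone of $\Phi'$ as $A\cup F$, where $A$ consists of upper vertices and $F\in\Sigma$. It lies in $\sigma\cup\{o\}$ for a maximal cone $\sigma$ of $\Sigma$. By (1), $\operatorname{mult}(A\cup F)\le\operatorname{mult}(\sigma)$.

**Claim.** *If $\operatorname{mult}(\sigma)>1$, then $\operatorname{mult}(A\cup F)\le\theta\operatorname{mult}(\sigma)$ or $\operatorname{mult}(F)>1$.*

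To prove the claim, follow the maximal cone containing $A\cup F$ through the construction, starting from $\sigma\cup\{o\}$. All coefficients in (2) lie in $(0,\theta]$. So if this cone is ever subdivided by a move (2), the first alternative holds.

Suppose this never happens. Then its upper vertices are always among $o$ and the $\hat v_j$, so the height adjustment does not affect it. It changes only when an edge $\{o,v_j\}$ is subdivided, and then it loses either $o$ or $v_j$. Once it has lost $o$, it never changes again.

Choose $G\in\mathcal G$ with $G\subseteq\sigma$, and let $v_i$ be its first vertex. The cone contains $G$ up to stage $i$. If it still contained $o$ after the subdivision of $\{o,v_i\}$, it would contain $\{o,\hat v_i\}\cup(G\setminus v_i)$. A move (2) would then subdivide it, contrary to assumption. So it loses $o$ while still containing $G$. Hence $G\subseteq F$ and $\operatorname{mult}(F)>1$. This proves the claim.

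*Part 2: refining the lower part.* Take $\Theta$ from Lemma 5.2. Replace each cone $A\cup F$ of $\Phi'$ by the cones $A\cup F'$, where $F'\in\Theta$ lies in $F$. Call the resulting triangulation $\Phi''$.

It is regular by (R). For $g$, expand a point in the vertices of its cone of $\Phi'$, keep only the lower terms, and apply the convex function of $\Theta$.

*Part 3: slicing.* Put
$$\ell=\frac{h-q\delta}{M},\qquad\Lambda=\{z\in\widehat N:h(z)\equiv\delta(z)\pmod M\}.$$
Then $[\widehat N:\Lambda]=M$, and $\ell$ is integral on $\Lambda$. Also $\Lambda\cap\ker\ell=\widehat N\cap\ker\ell$, which we have identified with $N_q$.

Upper vertices of $\Phi''$ have $\ell\le0$, since $q\ge M+1$. Lower vertices lie in $\Lambda$ and have $\ell\in\{0,1\}$.

Suppose $A\cup F'$ contains a vertex with $\ell=1$. Then the corresponding cone $F$ contains a vertex of height $1$. By (H), $A\subset\Lambda$. So Lemma 2.1 applies to $\Phi''$ and $\ell$.

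The slice $\Sigma'$ is a regular refinement of $\Sigma$ of level $q$, with $\Sigma'_0=\Sigma_0$. By Lemma 2.1(2),
$$\|\Sigma'\|\le(n+M)\|\Sigma\|+\frac qM\|\Theta\|\le3qn^2\|\Sigma\|.$$
Thus we have made a $q$-step.

*Part 4: multiplicities.* Let $\tau$ be a maximal cone of $\Sigma'$. By Lemma 2.1(1),
$$\mathbb Z\tau\oplus\mathbb Zw=\mathbb Z(A\cup F')$$
for a maximal cone $A\cup F'$ of $\Phi''$ and a vertex $w\in F'$ with $\ell(w)=1$. Therefore
$$\operatorname{mult}_q(\tau)=[\Lambda:\mathbb Z(A\cup F')]=\frac1M\,[\widehat N:\mathbb Z(A\cup F')].$$

Let $A\cup F$ be the maximal cone of $\Phi'$ in which $A\cup F'$ lies, and put $L=N\cap\operatorname{span}F$. Since $F$ has a vertex of height $1$, we have $[L:L\cap N_M]=M$. So $[L:\mathbb ZF']=M\operatorname{mult}_M(F')$, whereas $[L:\mathbb ZF]=\operatorname{mult}(F)$. Comparing determinants gives
$$\operatorname{mult}_q(\tau)=\operatorname{mult}(A\cup F)\cdot\frac{\operatorname{mult}_M(F')}{\operatorname{mult}(F)}.$$
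By the claim and Lemma 5.2(2), this is at most $\theta\operatorname{mult}(\sigma)$ if $\operatorname{mult}(\sigma)>1$, and it equals $1$ otherwise. The multiplicity of a face of $\tau$ divides that of $\tau$, so the proof is complete. ∎

For $V\ge1$, define
$$k(V)=\lceil(n+2)\ln V\rceil+n-1.$$
Since $\theta\le e^{-1/(n+2)}$, applying Proposition 5.3 a total of $\lceil(n+2)\ln V\rceil$ times gives a unimodular triangulation. Following this with Proposition 4.1 yields the next statement.

**Corollary 5.4.** *Let $\Sigma$ be regular of level $1$, with all multiplicities at most $V$, and with $\Sigma_0$ unimodular and flag. Let $q>1$ and $q\equiv1\pmod M$. Then $\Sigma$ has a quadratic refinement $\Sigma'$ of level $q^{k(V)}$ with*
$$\Sigma'_0=\Sigma_0,\qquad\|\Sigma'\|\le(3qn^2)^{k(V)}\|\Sigma\|.$$

## 6. Proof of Theorem A

Take $n=d+2$ and the corresponding $M$. Put
$$q_1=M+1,\qquad q_2=2M+1.$$
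These integers are coprime, since $2q_1-q_2=1$.

**One dilation.** Apply Corollary 5.4 with $q=q_1$ and $t=0$ to the fan over $T\times\{1\}$. We obtain a quadratic triangulation $T'$ of $bP$ that refines $bT$, where
$$b=q_1^{k(V)}.$$

**A Cayley cone.** Fix $r\in\{1,\dots,b\}$. In the lattice $N=\mathbb Z^d\times\mathbb Z^2$, consider
$$C=\{(x,s,t):\ s,t\ge0,\ x\in(rs+bt)P\}.$$
Use the height $h=s$, and define $\|\cdot\|$ by the coordinate $t$. The cone $C$ is subdivided into the cones over the polytopes
$$Q_\sigma=\operatorname{conv}\big(r\sigma\times\{(1,0)\}\ \cup\ b\sigma\times\{(0,1)\}\big),\qquad\sigma\in T.$$

This subdivision has a regular simplicial refinement $\Sigma$ with $\Sigma_0=T'$ and all vertices in $\{s+t=1\}$. To see this, let $f$ and $g$ be homogeneous convex functions on the cone over $P\times\{1\}$ that certify the regularity of $T$ and $T'$. Put $\pi(x,s,t)=(x,rs+bt)$. Consider the points $(rv,1,0)$ for vertices $v$ of $T$, and $(y,0,1)$ for vertices $y$ of $T'$.

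The weights $f\circ\pi$ on these points induce the subdivision into the $Q_\sigma$. For small $\varepsilon>0$, the weights $(f+\varepsilon g)\circ\pi$ induce a refinement of it, which equals $T'$ on the facet $s=0$. A sufficiently small generic perturbation of these weights gives $\Sigma$.

The triangulation $\Sigma$ has level $1$, and $\|\Sigma\|=1$. Its multiplicities are bounded by the normalized volumes of the $Q_\sigma$. Since $r\le b$, they are at most
$$V'=(d+1)\,b^dV.$$
Put
$$a=q_2^{k(V')},\qquad J=(3q_2n^2)^{k(V')}.$$
Neither number depends on $r$, and $\gcd(a,b)=1$.

Corollary 5.4 with $q=q_2$ gives a quadratic refinement $\Sigma'$ of level $a$. Each vertex of $\Sigma'$ has the form $(y,0,1)$, or the form $(x,a,t)$ with $0\le t\le J$.

**Slicing.** Let $j\ge J$ be an integer, and put $\ell=t-js/a$. This form equals $1$ on vertices of the first kind, and is a nonpositive integer on those of the second kind. It takes both signs on $C$.

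Apply Lemma 2.1 in the lattice $N_a$. All vertices of the slice have the form $(x,a,j)$. The slice is therefore a regular lattice triangulation of
$$(ra+jb)P,$$
and it refines $(ra+jb)T$.

It is unimodular by Lemma 2.1(1), since $N_a\cap\ker\ell=\mathbb Z^d\times\mathbb Z(a,j)$. It is flag by (E3), being an induced subcomplex of an iterated edge subdivision of $\Sigma'$. So it is quadratic.

**All large dilations.** Let $c\ge(a+J)b$. Since $a$ and $b$ are coprime, there is $r\in\{1,\dots,b\}$ with $ra\equiv c\pmod b$. Then $j=(c-ra)/b$ is an integer with $j\ge J$. Hence $cP$ has a quadratic triangulation refining $cT$.

Finally, $q_1$, $q_2$ and $n$ depend only on $d$. So $k(V)$ and $\ln b$ are $O_d(\ln 2V)$. The same then holds for $\ln V'$, $k(V')$, $\ln a$ and $\ln J$. Therefore $(a+J)b\le(2V)^{C_d}$ for a constant $C_d$ depending only on $d$. ∎
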